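\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\er}{\varepsilon}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\exc}{\mathrm{exc}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{On asymptotic and Lieb--Robinson velocities of ergodic $XY$ spin chains}
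\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study isotropic $XY$ spin chains whose effective Hamiltonian $H$ is a bounded ergodic Schr\"odinger operator. Without any reducibility, smoothness or arithmetic assumption, we prove that the asymptotic velocity of $H$ exists almost surely, as a limit over all times. Its absolute value is $g(H)$, where $g$ is an explicit function of the Lyapunov exponent. For continuous quasiperiodic potentials, the limit exists on the absolutely continuous subspace for every phase, and the optimal Lieb--Robinson velocity is
$$\mathfrak v_*=2\max_{E\in\R}g(E).$$
An example shows that exceptional phases can occur on the singular subspace. We also prove that, for an arbitrary bounded potential, absolutely continuous spectrum implies ballistic transport without time averaging.
\end{abstract}
\maketitle

\section{Introduction}
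Let $\{V_j\}_{j\in\Z}$ be a bounded real sequence. The isotropic $XY$ chain on a finite interval $\Lambda=[m,n]\subset\Z$ is the operator
$$
\mathbf H_\Lambda=-\sum_{j=m}^{n-1}(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1})-\sum_{j=m}^nV_j\sigma^z_j
$$
in $\otimes_{j\in\Lambda}\C^2$, where $\sigma_j^{x,y,z}$ are the Pauli matrices at site $j$. Write $O(t)=e^{it\mathbf H_\Lambda}Oe^{-it\mathbf H_\Lambda}$. We call $\mathfrak v>0$ \emph{admissible} if there are $C,\eta>0$ such that
\begin{equation}\label{LR}
\|[O_1(t),O_2]\|\le C\|O_1\|\|O_2\|e^{-\eta(r-l-\mathfrak v|t|)}
\end{equation}
for all $t$, all $\Lambda$, all $l<r$ in $\Lambda$, all $O_1$ acting on the sites $\le l$, and all $O_2$ acting on the sites $\ge r$. Admissible velocities exist by \cite{LR}. Their infimum $\mathfrak v_*$ is the \emph{Lieb--Robinson velocity}.

The Jordan--Wigner transform relates the chain to the effective Hamiltonian
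$$
(H\psi)_n=\psi_{n+1}+\psi_{n-1}+V_n\psi_n,\qquad \psi\in\ell^2(\Z).
$$
Let $(X\psi)_n=n\psi_n$ and $A=i[H,X]$, so that $(A\psi)_n=i(\psi_{n+1}-\psi_{n-1})$. Put
\begin{equation}\label{AT}
A_T=\frac1T\int_0^Te^{itH}Ae^{-itH}\,dt=\frac{e^{iTH}Xe^{-iTH}-X}{T},
\end{equation}
where the second equality holds on the domain of $X$. The strong limit $Q$ of $A_T$ as $T\to+\infty$, when it exists, is the \emph{asymptotic velocity}. If also $\ker Q=\{0\}$, one speaks of \emph{strong ballistic transport}.

Periodic operators have strong ballistic transport \cite{AsK,DLY}, and Damanik, Lukic and Yessen \cite{DLY} deduced the bound $\mathfrak v_*\ge2\|Q\|$. Kachkovskiy \cite{K} treated quasiperiodic operators whose cocycles are $L^2$-reducible. He obtained $Q$ along a sequence of times for almost every phase. For an absolutely continuous integrated density of states $N$, he also proved $\mathfrak v_*\ge\frac2\pi\esssup dE/dN$.

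The closest later work is that of Ge and Kachkovskiy \cite{GK}. Assuming smooth reducibility, they obtained the limit for all phases after compressing $A$ to an exhausting family of spectral subspaces, and found the speed $1/(\pi N')$. They removed the compression under an integral bound on the conjugacies. Zhao \cite{Z} proved ballistic moment bounds for small analytic potentials with Diophantine frequencies. Zhang and Zhao \cite{ZZ} proved that the transport exponents equal one for analytic one-frequency operators with absolutely continuous spectrum. Rapidly approximable limit-periodic operators are treated in \cite{F,HG}. For a general potential with absolutely continuous spectrum, the Guarneri--Combes--Last theorem \cite{L} gives ballistic bounds on time averages. To our knowledge, removing the average has remained open; see \cite{GK,DMY,BDFY}.

In this paper we prove that $Q$ exists almost surely for every bounded ergodic family, and we compute $\mathfrak v_*$ for every continuous quasiperiodic potential. The main argument is deterministic and compares two estimates. The decay of the Green function bounds from below the time that a wave packet needs to leave $[1,L]$. The Plancherel identity bounds from above the total time that it spends there. On the absolutely continuous spectrum the two bounds agree, and this determines the speed.

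Section 2 introduces the function $g$, and Section 3 contains the results. Section 4 establishes the two estimates, which are applied to the asymptotic velocity in Section 5. Section 6 deals with the spin chain. Section 7 constructs an exceptional phase, and Section 8 treats analytic potentials.

\section{The density of states and the group velocity}
For an interval $I\subset\Z$, let $H_I$ be the restriction of $H$ to $\ell^2(I)$, and let $G_I(m,n;z)$ be the matrix elements of $(H_I-z)^{-1}$. For finite $I$, let $\nu_I$ be the normalized eigenvalue counting measure of $H_I$. For every polynomial $f$ and every interval $\Lambda\supset I$,
\begin{equation}\label{trace}
\int f\,d\nu_I=\frac1{|I|}\sum_{n\in I}\langle\delta_n,f(H_\Lambda)\delta_n\rangle+O(|I|^{-1}).
\end{equation}
We say that $H$ \emph{has density of states} $N$ if $\nu_{[1,L]}$ and $\nu_{[-L,0]}$ converge weakly to $N$ as $L\to\infty$. It does so \emph{uniformly} if $\nu_I\to N$ whenever $|I|\to\infty$.

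An \emph{ergodic family} $H(x)$ has potentials $V_n=v(\Phi^nx)$, where $\Phi$ is an invertible ergodic transformation of a probability space and $v$ is bounded and measurable. Let $\mu_x$ be the spectral measure of $\delta_0$. By \eqref{trace} and Birkhoff's theorem, almost every $H(x)$ has density of states $N=\int\mu_x\,dx$. A \emph{quasiperiodic family} has potentials $V_n=v(x+n\alpha)$, where $v\in C(\T^d)$ and $1,\alpha_1,\dots,\alpha_d$ are rationally independent. By unique ergodicity, every member of such a family has density of states $N$ uniformly. The same is true of every almost periodic potential.

Let $\nu$ be a weak limit of measures $\nu_{I_k}$ with $|I_k|\to\infty$. Unless stated otherwise, $\nu=N$. Define
$$
\gamma(z)=\int\log|z-E|\,d\nu(E),\qquad \cZ=\{E\in\R:\gamma(E)=0\}.
$$
For an ergodic family, $\gamma$ is the Lyapunov exponent by the Thouless formula. Locally uniformly outside $[-\|H\|,\|H\|]$, we have
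\begin{equation}\label{det}
|I_k|^{-1}\log|\det(H_{I_k}-z)|\to\gamma(z).
\end{equation}
By Cramer's rule,
\begin{equation}\label{corner}
|G_{[m,n]}(m,n;z)|=|\det(H_{[m,n]}-z)|^{-1}.
\end{equation}
The left side is at most $1/|\im z|$, so $\gamma\ge0$ off the real axis. Since $\gamma(E+iy)$ decreases to $\gamma(E)$ as $y\downarrow0$, we have $\gamma\ge0$ everywhere. The Poisson formula for the logarithm gives
\begin{equation}\label{poisson}
\frac{\gamma(E+iy)}y=\frac1\pi\int\frac{\gamma(E')\,dE'}{(E-E')^2+y^2},\qquad y>0.
\end{equation}
This ratio increases as $y\downarrow0$. For \emph{every} $E\in\R$ we define
$$
\tau(E)=\lim_{y\downarrow0}\frac{\gamma(E+iy)}y=\frac1\pi\int\frac{\gamma(E')\,dE'}{(E-E')^2}\in(0,\infty],\qquad g(E)=\frac1{\tau(E)}.
$$

\begin{lemma}\label{glemma}
The function $g$ is upper semicontinuous, vanishes outside $\cZ$, and attains its maximum. For Lebesgue almost every $E\in\cZ$ we have $\tau(E)=\pi\nu'(E)$, where $\nu'$ is the density of the absolutely continuous part of $\nu$. The singular part $\nu_{\rm s}$ vanishes on $\{g>0\}$.
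\end{lemma}
\begin{proof}
The function $\tau$ is a supremum of positive continuous functions and is infinite outside the bounded set $\cZ$. This gives the first statement. For $E\in\cZ$ we have $\gamma(E+iy)=\int_0^y\partial_y\gamma$, and $\pi^{-1}\partial_y\gamma$ is the Poisson integral of $\nu$. As $y\downarrow0$, this Poisson integral tends to $\nu'(E)$ Lebesgue almost everywhere, and to $\infty$ almost everywhere with respect to $\nu_{\rm s}$.
\end{proof}

\section{Main results}
Let $\cH_{\ac}$ and $\cH_{\rm sc}$ be the absolutely continuous and singular continuous subspaces of $H$. Let $P_{\ac}$ be the projection onto $\cH_{\ac}$, and let $\mu_\psi$ be the spectral measure of a vector $\psi$. If $H$ has a density of states, put
$$
\cH_{\exc}=\one_{\{g>0\}}(H)\,\cH_{\rm sc}.
$$

\begin{theorem}\label{main}
\textup{(1)} Suppose that $H$ has a density of states. There is a bounded self-adjoint operator $Q$ commuting with $H$, with $|Q|=g(H)P_{\ac}$ and $\ker Q=\cH_{\ac}^\perp$, such that
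$$
\lim_{T\to+\infty}A_T\psi=Q\psi\qquad\text{for all }\psi\perp\cH_{\exc}.
$$
This applies to every phase of every quasiperiodic family.

\textup{(2)} For an ergodic family, $\cH_{\exc}=\{0\}$ for almost every $x$. For almost every $x$, therefore, $A_T\to Q(x)$ strongly on $\ell^2(\Z)$, and
$$
|Q(x)|=g(H(x)),\qquad \|Q(x)\|=\esssup g=\esssup_{E\in\cZ}\frac1{\pi N'(E)}.
$$
\end{theorem}
The essential suprema refer to Lebesgue measure, and the last one is $0$ if $|\cZ|=0$. Thus an ergodic family almost surely has strong ballistic transport if and only if its spectrum is almost surely purely absolutely continuous.

A ballistic lower bound holds even without a density of states.

\begin{theorem}\label{general}
Let $V$ be any bounded real sequence. For $\psi\in\cH_{\ac}$ and $\er>0$,
\begin{equation}\label{minvel}
\limsup_{t\to+\infty}\sum_{|n|\le\er t}|(e^{-itH}\psi)_n|^2\le\sup_{|S|\le2\pi\er}\mu_\psi(S).
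\end{equation}
Consequently, for every $\psi$ with $P_{\ac}\psi\ne0$ and every $p>0$,
$$
\liminf_{t\to+\infty}t^{-p}\sum_n|n|^p|(e^{-itH}\psi)_n|^2>0.
$$
\end{theorem}

\begin{theorem}\label{LRth}
If $H$ has a density of states, then $\mathfrak v_*\ge2\max g$. If it has one uniformly, in particular for every phase of a quasiperiodic family, then
$$
\mathfrak v_*=2\max_{E\in\R}g(E).
$$
\end{theorem}

It is natural to ask whether, for quasiperiodic families, Theorem \ref{main}(2) holds for every phase, and whether $\mathfrak v_*=2\|Q\|$. Both statements are false in general.

\begin{theorem}\label{example}
There is a quasiperiodic family with $d=1$ such that $Q(x)=0$ for almost every $x$, the operators $A_T$ have no strong limit at $x=0$, and $\mathfrak v_*>0$.
\end{theorem}

\subsection{Concrete classes of operators}
For analytic $v$ and $d=1$, let $\gamma(z,\er)$ be the Lyapunov exponent of the potential $v(x+i\er+n\alpha)$ at energy $z$. An energy $E$ is \emph{subcritical} if $\gamma(E,\er)=0$ for all small $|\er|$.

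\begin{cor}\label{analytic}
Let $d=1$, let $v$ be analytic, and let $\alpha$ be irrational. Then $g(E)>0$ only at subcritical energies.

For the almost Mathieu potential $v(x)=2\lambda\cos2\pi x$, the asymptotic velocity exists for all $\lambda$, all irrational $\alpha$ and all $x$. If $|\lambda|<1$, its kernel is trivial. If $|\lambda|\ge1$, then $Q(x)=0$ and $\mathfrak v_*=0$.
\end{cor}

By the gap labelling theorem, each spectral gap $G_k$ of a quasiperiodic family has its own label $k\in\Z^d\setminus\{0\}$, and $N((-\infty,E])\equiv k\cdot\alpha \pmod 1$ for $E\in G_k$.

\begin{cor}\label{sharp}
Suppose that $\alpha$ is Diophantine, that $\gamma=0$ on the spectrum, and that $|G_k|\le Ce^{-c|k|}$. Then $\mathfrak v_*=2\|Q(x)\|$ for almost every $x$.
\end{cor}

For Diophantine $\alpha$, these hypotheses hold for sufficiently small analytic $v$ on $\T^d$ (see \cite{E,HA} and \cite[Theorem 1.2]{LYZZ}). They also hold for the almost Mathieu operator with $0<|\lambda|<1$ (see \cite{BJ} and \cite[Theorem 1.1]{LYZZ}). In these cases the lower bound of \cite{K} is the exact velocity. We do not decide whether the phenomena of Theorem \ref{example} can occur for some analytic potential.

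\section{Propagation estimates}
Write $H_+=H_{[1,\infty)}$ and $H_-=H_{(-\infty,0]}$. Let $\one_{\le L}$ and $\one_{>L}$ be the projections onto the indicated sites.

\begin{lemma}\label{green}
Let $[m,n]\subset\Lambda$, and let $z$ be at distance at least $y>0$ from $[-\|H\|,\|H\|]$. Then
\begin{gather*}
|G_\Lambda(m,n;z)|\le(1+y^{-1})^2|\det(H_{[m,n]}-z)|^{-1},\\
\|\one_{>n}(H_\Lambda-z)^{-1}\delta_m\|\le y^{-1}|G_\Lambda(m,n;z)|.
\end{gather*}
\end{lemma}
\begin{proof}
Restrict the equation for $(H_\Lambda-z)^{-1}\delta_n$ to $\Lambda'=\Lambda\cap(-\infty,n]$. This gives $G_\Lambda(m,n)=(1-G_\Lambda(n+1,n))G_{\Lambda'}(m,n)$, where matrix elements outside $\Lambda$ are zero. Repeating this at the left end and using \eqref{corner} gives the first bound. For the second, note that the restriction $\phi$ of $(H_\Lambda-z)^{-1}\delta_m$ to $\Lambda''=\Lambda\cap(n,\infty)$ solves $(H_{\Lambda''}-z)\phi=-G_\Lambda(n,m)\delta_{n+1}$.
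\end{proof}

For the rest of this section, $L_k\to\infty$ is a sequence such that $\nu_{[1,L_k]}\to\nu$, and $\tau$ is defined from $\nu$. The next lemma is an energy-localized form of the contour estimates used in \cite{DT}.

\begin{lemma}\label{maxvel}
Let $J=H$ or $J=H_+$, and let $s\ge0$. If $\psi\in\Ran\one_{\{\tau>s\}}(J)$, then
$$
\sup_{|t|\le sL_k}\|\one_{>L_k}e^{-itJ}\psi\|\to0.
$$
\end{lemma}
\begin{proof}
The set $U=\{\tau>s\}$ is open. By density, we may take $\psi=f(J)\delta_m$ with $f\in C_c(U)$. Choose $\rho>0$ such that the closed $\rho$-neighborhood $K$ of $\supp f$ lies in $U$. By compactness and the monotonicity of \eqref{poisson}, there is $\er>0$ such that
$$
\gamma(E\pm iy)\ge(s+3\er)y\qquad(E\in K,\ 0<y\le\er).
$$
Fix $y\le\er$ so small that $\er\rho^2/y>(s+\er)y$.

Write $L=L_k$, $\beta=\er L/y$ and $\kappa(z)=\sqrt{\beta/\pi}\,e^{-\beta z^2}$. The entire functions $f*\kappa$ converge to $f$ uniformly on $\R$. It therefore suffices to estimate $\one_{>L}F(J)\delta_m$, where $F(z)=e^{-itz}(f*\kappa)(z)$. Cauchy's formula gives
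$$
F(J)=\frac1{2\pi i}\sum_\pm\pm\int_\R F(E\pm iy)(J-E\mp iy)^{-1}\,dE,
$$
and for $|t|\le sL$ we have
$$
|F(E\pm iy)|\le e^{(s+\er)Ly}\,(|f|*\kappa)(E).
$$

For $E\in K$ and large $k$, Lemma \ref{green} and \eqref{det} give
$$
\|\one_{>L}(J-E\mp iy)^{-1}\delta_m\|\le Ce^{-(s+2\er)Ly}.
$$
Here we used $\nu_{[m,L_k]}\to\nu$, which follows from \eqref{trace}. Hence $K$ contributes $O(e^{-\er Ly})$ to the integral.

Outside $K$, the resolvent has norm at most $1/y$, and $\int_{\R\setminus K}|f|*\kappa\le\|f\|_1e^{-\beta\rho^2}$. This contribution also tends to zero, by the choice of $y$.
\end{proof}

The converse estimate is the central step. Its Plancherel part is of the kind behind the Guarneri--Combes--Last bound, but here the exact constant matters. The identity in its first statement is familiar from Kotani theory and from the asymptotics of Christoffel functions; compare \cite{DS,ALS}.

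\begin{prop}\label{transit}
Let $\psi\in\cH_{\ac}(H_+)$. Then $\tau=\pi\nu'<\infty$ almost everywhere with respect to $\mu_\psi$. If $t_k/L_k\to s>0$ and $0<\theta<1$, then
\begin{equation}\label{escape}
\limsup_{k\to\infty}\|\one_{\le\theta L_k}e^{-it_kH_+}\psi\|^2\le\mu_\psi(\{\tau>s\}).
\end{equation}
\end{prop}
\begin{proof}
Let $\mu$ be the spectral measure of the cyclic vector $\delta_1$, and let $w$ be the density of its absolutely continuous part. Represent $H_+$ as multiplication by $E$ in $L^2(\mu)$, so that $\delta_n$ becomes a real polynomial $p_n$. Choose a Borel set $S$ of full Lebesgue measure in $\{w>0\}$ with $\mu_{\rm s}(S)=\nu_{\rm s}(S)=0$. The vectors $\psi_K=\one_Kw^{-1/2}$, with $K\subset S$ compact, span a dense subspace of $\cH_{\ac}(H_+)$. The spectral measure of $\psi_K$ is $\one_K\,dE$.

We have $(e^{-itH_+}\psi_K)_n=\int_Ke^{-itE}p_nw^{1/2}\,dE$. By Plancherel's theorem,
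$$
\int_\R|(e^{-itH_+}\psi_K)_n|^2\,dt=2\pi\int_Kp_n^2w\,dE=2\pi\mu_{\delta_n}(K).
$$
Put $P_k=\one_{\le L_k}$ and $U_k(\sigma)=e^{-i\sigma L_kH_+}$. The measures $L_k^{-1}\sum_{n\le L_k}\mu_{\delta_n}$ converge weakly to $\nu$ by \eqref{trace}. Since $K$ is closed,
\begin{equation}\label{sojourn}
\limsup_k\int_\R\|P_kU_k(\sigma)\psi_K\|^2\,d\sigma\le2\pi\nu(K)=2\int_K\pi\nu'\,dE.
\end{equation}

Let $\Pi_\sigma=\one_{\{\tau>|\sigma|\}}(H_+)$. By Lemma \ref{maxvel}, $(1-P_k)U_k(\sigma)\Pi_\sigma\psi_K\to0$ for each $\sigma\in\R$. Expanding the square, we get
$$
\|(P_k-\Pi_\sigma)U_k(\sigma)\psi_K\|^2=\|P_kU_k(\sigma)\psi_K\|^2-\|\Pi_\sigma\psi_K\|^2+o(1),
$$
with a uniformly bounded error. Also $\int_{-R}^R\|\Pi_\sigma\psi_K\|^2d\sigma=2\int_K\min(\tau,R)\,dE$. Together with \eqref{sojourn}, this gives
$$
\limsup_k\int_{-R}^R\|(P_k-\Pi_\sigma)U_k(\sigma)\psi_K\|^2\,d\sigma\le2\int_K\bigl(\pi\nu'-\min(\tau,R)\bigr)\,dE.
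$$
The left side is nonnegative and nondecreasing in $R$. As $R\to\infty$, the right side tends to $2\int_K(\pi\nu'-\tau)\,dE$, and $\tau\ge\pi\nu'$ almost everywhere by Lemma \ref{glemma}. Therefore $\tau=\pi\nu'$ almost everywhere on $K$, and the left side vanishes for every $R$. This proves the first statement. By linearity and density,
\begin{equation}\label{L2}
\int_{-R}^R\|(P_k-\Pi_\sigma)U_k(\sigma)\psi\|^2\,d\sigma\to0\qquad\text{for all }\psi\in\cH_{\ac}(H_+).
\end{equation}

It remains to remove the integration in time. Let $\chi$ equal $1$ up to $\theta L_k$, equal $0$ from $L_k$ on, and be linear in between. Then $\|[H_+,\chi(X)]\|\le2/((1-\theta)L_k)$, so
$$
\|\one_{\le\theta L_k}e^{-it_kH_+}\psi\|\le\|P_kU_k(\sigma)\psi\|+\frac{2|\sigma-t_k/L_k|}{1-\theta}\|\psi\|.
$$
Average this over $\sigma\in[s,s+\er]$ and apply \eqref{L2}. The upper limit of the left side is at most $\|\Pi_s\psi\|+2\er\|\psi\|/(1-\theta)$. Letting $\er\to0$ proves \eqref{escape}.
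\end{proof}

By reflection, Lemma \ref{maxvel} and Proposition \ref{transit} have counterparts on the left half-line.

\section{Proofs of Theorems \ref{main} and \ref{general}}
The operator $H_0=H_-\oplus H_+$ differs from $H$ by an operator of rank two. By the Kato--Rosenblum theorem \cite[Theorem XI.8]{RS}, there is a unitary map $W:\cH_{\ac}(H)\to\cH_{\ac}(H_0)$ that intertwines $H$ and $H_0$ and satisfies
\begin{equation}\label{wave}
\|e^{-itH}\psi-e^{-itH_0}W\psi\|\to0,\qquad t\to+\infty.
\end{equation}
If $W\psi=\varphi_-\oplus\varphi_+$, then $\mu_\psi=\mu_{\varphi_-}+\mu_{\varphi_+}$.

\begin{proof}[Proof of Theorem \ref{general}]
Let $t_k\to\infty$ realize the upper limit in \eqref{minvel}. Fix $\theta\in(0,1)$ and put $L_k=\lceil\er t_k/\theta\rceil$. After passing to a subsequence, $\nu_{[1,L_k]}$ and $\nu_{[1-L_k,0]}$ converge to probability measures $\nu_+$ and $\nu_-$. By Chebyshev's inequality, the sets $S_\pm=\{\pi\nu_\pm'>\theta/\er\}$ have measure at most $\pi\er/\theta$. By \eqref{wave} and Proposition \ref{transit}, the left side of \eqref{minvel} is at most
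$$
\mu_{\varphi_+}(S_+)+\mu_{\varphi_-}(S_-)\le\mu_\psi(S_+\cup S_-).
$$
Since $\mu_\psi$ is absolutely continuous, letting $\theta\to1$ gives \eqref{minvel}.

For a general $\psi$, let $\phi=P_{\ac}\psi\neq0$ and $P=\one_{\{|X|\le\er t\}}$. Then
$$
\|\phi\|^2=\langle e^{-itH}\phi,e^{-itH}\psi\rangle\le\|Pe^{-itH}\phi\|\|\psi\|+\|\phi\|\|(1-P)e^{-itH}\psi\|.
$$
The right side of \eqref{minvel} tends to $0$ with $\er$. Hence $\|(1-P)e^{-itH}\psi\|\ge\|\phi\|/2$ for a suitable $\er$ and all large $t$. The moment bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Put $Q_0=(-g(H_-))\oplus g(H_+)$. Define $Q=W^*Q_0W$ on $\cH_{\ac}$ and $Q=0$ on $\cH_{\ac}^\perp$. Then $Q$ commutes with $H$, and $|Q|=g(H)P_{\ac}$. The first statement of Proposition \ref{transit} gives $\ker Q=\cH_{\ac}^\perp$.

Let $M=\max g+6\|H\|$ and $h(\xi)=\max(-M,\min(\xi,M))$. The power series of the exponential gives $|\langle\delta_n,e^{-itH}\delta_m\rangle|\le2^{1-|n-m|}$ when $|n-m|\ge2e\|H\|t$. Hence $(X/t-h(X/t))e^{-itH}\delta_m\to0$. By \eqref{AT} and uniform boundedness,
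$$
A_t-e^{itH}h(X/t)e^{-itH}\to0\quad\text{strongly}.
$$
It therefore suffices to prove that
\begin{equation}\label{goal}
\|(h(X/t)-Q)e^{-itH}\psi\|\to0
\end{equation}
on each of the three summands of $\cH_{\exc}^\perp=\cH_{\rm pp}\oplus\one_{\{g=0\}}(H)\cH_{\rm sc}\oplus\cH_{\ac}$.

For eigenvectors, \eqref{goal} holds because $h(X/t)\to0$ strongly; this case is due to Simon \cite{S1}. On the second summand $\tau=\infty$. Lemma \ref{maxvel} then gives $\one_{\{|X|>\delta t\}}e^{-itH}\psi\to0$ for every $\delta>0$, which implies \eqref{goal}.

On $\cH_{\ac}$, by \eqref{wave} and reflection, we need to show that
\begin{equation}\label{halfgoal}
\|(h(X/t)-g(H_+))e^{-itH_+}\varphi\|\to0,\qquad\varphi\in\cH_{\ac}(H_+).
\end{equation}
Fix $\delta>0$ and write $\varphi=\sum_j\varphi_j$, where $\varphi_j=\one_{[j\delta,(j+1)\delta)}(g(H_+))\varphi$ and $0\le j\le M/\delta$. Apply Lemma \ref{maxvel} with $L=\lfloor(j+2)\delta t\rfloor$ and $s=1/((j+1)\delta)$. It shows that the mass of $e^{-itH_+}\varphi_j$ in $X/t>(j+2)\delta$ tends to zero. For $j\ge2$, apply \eqref{escape} with $L=\lfloor j\delta t\rfloor$, $s=1/(j\delta)$ and $\theta=1-1/(2j)$. It shows that the mass in $X/t<(j-1)\delta$ tends to zero as well; for $j\le1$ this region is empty. So the upper limit in \eqref{halfgoal} is at most
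$$
3\delta\sum_j\|\varphi_j\|\le3\delta(1+M/\delta)^{1/2}\|\varphi\|.
$$
Letting $\delta\to0$ proves \eqref{halfgoal}.

(2) We use two theorems of Kotani; see \cite{Ko}, and \cite{D} for the discrete case. First, the absolutely continuous spectral type of almost every $H(x)$ is Lebesgue measure on $\cZ$. Second,
$$
N'(E)=\int\frac{d\mu_{x,\ac}}{dE}(E)\,dx\qquad\text{for almost every }E\in\cZ.
$$
Let $F=\{g>0\}\subset\cZ$. Lemma \ref{glemma} and the second theorem give
$$
\int\mu_x(F)\,dx=N(F)=\int_FN'\,dE=\int\mu_{x,\ac}(F)\,dx.
$$
Thus the singular part of $\mu_x$ vanishes on $F$ almost surely. By covariance, the same holds for the spectral measure of each $\delta_n$. Hence $\cH_{\exc}=\{0\}$ and $g(H)P_{\ac}=g(H)$. The formula for the norm follows from the first theorem and Lemma \ref{glemma}.
\end{proof}

\begin{remark}
Suppose that the cocycle at energy $E$ is conjugate to a unitary one by some $B\in L^2$ with $|\det B|=1$. Applying the same conjugacy at $E+iy$ gives $\gamma(E+iy)\le y\|B\|_{L^2}^2$, so $g(E)>0$. Under the hypothesis of \cite{K}, this holds for $N$-almost every $E$. Then $N$ is absolutely continuous by Lemma \ref{glemma}, and $\ker Q(x)=\{0\}$ almost surely. Theorem \ref{main} therefore contains Theorems 3.1 and 3.2 of \cite{K}.
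\end{remark}

\section{Proof of Theorem \ref{LRth}}
The passage between the chain and $H$ follows the scheme of \cite{HSS,DLY,DLLY}. Put $a_j=\frac12(\sigma_j^x-i\sigma_j^y)$ and $c_j=a_j\prod_{l\in\Lambda,\,l<j}(-\sigma^z_l)$. The $c_j$ satisfy the canonical anticommutation relations, and $\mathbf H_\Lambda=-2\sum_{j,k}(H_\Lambda)_{jk}c_j^*c_k+\mathrm{const}$. Consequently,
\begin{equation}\label{JW}
c_j(t)=\sum_k\langle\delta_j,e^{2itH_\Lambda}\delta_k\rangle\,c_k.
\end{equation}

\emph{Lower bound.} Suppose that $\mathfrak v=2u$ is admissible, and take $\Lambda=[1,L]$. We have $c_1=a_1$, $[c_k,a_L^*]=0$ for $k<L$, and $\|[c_L,a_L^*]\|=1$. So \eqref{LR} and \eqref{JW} give
$$
|\langle\delta_1,e^{-itH_\Lambda}\delta_L\rangle|\le\min\bigl(1,Ce^{-\eta(L-1-u|t|)}\bigr).
$$
Let $z=E+iy$ with $0<y<\eta u$. Write $(H_\Lambda-z)^{-1}=i\int_0^\infty e^{itz}e^{-itH_\Lambda}dt$ and split the integral at $t=(L-1)/u$. We obtain
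$$
|G_\Lambda(1,L;z)|\le C_ye^{-y(L-1)/u}.
$$
By \eqref{det} and \eqref{corner}, $\gamma(E+iy)\ge y/u$. Hence $g(E)\le u$ for every $E$.

\emph{Upper bound.} Let $u>\max g$ and $M=\|H\|+2$. Let $\Gamma$ be the boundary of the rectangle with vertices $\pm M\pm iy$. For small $y$ we have $\gamma>y/u$ on $\Gamma$. On the horizontal sides this follows from compactness and the monotonicity of \eqref{poisson}, and on the vertical sides $\gamma\ge\log2$.

Put $\eta=y/u$. Since $H$ has its density of states uniformly, \eqref{det} gives $|\det(H_I-z)|\ge ce^{\eta|I|}$ for all finite intervals $I$ and all $z\in\Gamma$. Cauchy's formula on $\Gamma$ and Lemma \ref{green} now give, uniformly in $\Lambda$,
\begin{equation}\label{onebody}
|\langle\delta_j,e^{2itH_\Lambda}\delta_k\rangle|\le Ce^{-\eta(|j-k|-2u|t|)}.
\end{equation}

Let $O_1,O_2$ be as in \eqref{LR}. By symmetry we may take $t>0$. Let $b=-2(c_l^*c_{l+1}+c_{l+1}^*c_l)$ be the term of $\mathbf H_\Lambda$ that couples $l$ to $l+1$. The operators $c_k$ and $c_k^*$ with $k<r$ commute with $O_2$. So \eqref{JW}, \eqref{onebody} and the Leibniz rule give
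$$
\|[b(s),O_2]\|\le C\|O_2\|e^{-\eta(r-l-2us)},\qquad s\ge0.
$$
Put $\mathbf H'=\mathbf H_\Lambda-b$ and
$$
F(s)=e^{is\mathbf H_\Lambda}e^{i(t-s)\mathbf H'}O_1e^{-i(t-s)\mathbf H'}e^{-is\mathbf H_\Lambda}.
$$
Then $F(0)$ acts on the sites $\le l$, $F(t)=O_1(t)$, and $\dot F=i[b(s),F]$. The commutator $Y(s)=[F(s),O_2]$ satisfies $Y(0)=0$ and
$$
\dot Y=i[b(s),Y]+i[[b(s),O_2],F].
$$
The first term generates a norm-preserving evolution. Therefore
$$
\|[O_1(t),O_2]\|\le2\|O_1\|\int_0^t\|[b(s),O_2]\|\,ds.
$$
This proves \eqref{LR} with $\mathfrak v=2u$.\qed

\section{Proof of Theorem \ref{example}}
We add small, narrow bumps to $v$ while passing through a sequence of rational frequencies. Each bump removes a portion of $\cZ$, but leaves the speed on the remaining energies almost unchanged. Slow deformations of periodic potentials were used by Avila \cite{A3} for other counterexamples.

\subsection{Periodic pairs}
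For any real $\alpha$ and bounded measurable $v$ on $\T$, define $\gamma\ge0$ and $\cZ(\alpha,v)$ from $N=\int\mu_x\,dx$. We use a semicontinuity property, as in \cite{AD}. If $\alpha_j\to\alpha$, and $v_j\to v$ in $L^1$ with a uniform bound, then
\begin{equation}\label{usc}
|\cZ(\alpha_j,v_j)\setminus\cZ(\alpha,v)|\to0.
\end{equation}
Indeed, the moments of the measures $N_j$ converge. Hence $\gamma_j\to\gamma$ in $L^1_{\rm loc}(\R)$, and the integral of $\gamma$ over the set in \eqref{usc} tends to zero.

A \emph{periodic pair} consists of a reduced fraction $\alpha=p/q$ and $v\in C^\infty(\T)$. Let
$$
S(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},\qquad M_n(x)=S(x+(n-1)\alpha)\cdots S(x),
$$
and let $D(E,x)=\tr M_q(x)$. Then $\cZ=\{E:\max_x|D|\le2\}$. Put $\cE=\{E:\max_x|D|<2\}$.

Where $|D|<2$, the matrix $M_q(x)$ has a unique eigenvector $w=(w_1,w_2)^T$ with $w_1>0$ and $\im(w_1\bar w_2)=1$. It depends smoothly on $(E,x)$. Put $r=w_1^2/2$, $B=(w,\bar w)$ and $\Omega_\theta=\operatorname{diag}(e^{i\theta},e^{-i\theta})$. Since $S(x)$ preserves the form $\im(w_1\bar w_2)$,
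\begin{equation}\label{conj}
S(x)B(x)=B(x+\alpha)\Omega_{\omega(x)},\qquad w_1(x)w_1(x+\alpha)\sin\omega(x)=1,
\end{equation}
with a smooth function $\omega$ taking values in $(0,\pi)$. In particular, $r(E,x)r(E,x+\alpha)\ge1/4$. Direct computation gives $(B\Omega_\theta B^{-1})_{12}=-2r\sin\theta$, and so
\begin{equation}\label{rformula}
r=|(M_q)_{12}|/\sqrt{4-D^2}.
\end{equation}
By Floquet theory, $\mu_x$ has density $r(E,x)/\pi$. The density of states of $H(x)$ has density $\tau_x/\pi$, where $\tau_x(E)=q^{-1}\sum_{n<q}r(E,x+n\alpha)$. With respect to the latter measure, $\arccos(D(\cdot,x)/2)$ is uniformly distributed on $[0,\pi]$.

For $E\in\cE$, let $\bar\tau(E)=\int r(E,x)\,dx$. Call the pair \emph{good} if
$$
\mu_0(\{E\in\cE:\bar\tau(E)<1\})>1/2.
$$
The pair $(0,0)$ is good, since for it this measure equals $2/3$. For fixed $\alpha$, goodness persists under uniformly small changes of $v$.

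An arbitrarily small uniform change of $v$ also ensures that $|\cZ\setminus\cE|=0$. To see this, note that the discriminant of the polynomial $D(\cdot,x)^2-4$ is a polynomial in the $q$ values of the potential. It is not identically zero, because widely separated values give disjoint bands. Approximate $v$ by a trigonometric polynomial for which the discriminant is nonzero at $x=0$. Then $H(x)$ has a closed gap for only finitely many $x$. With finitely many exceptions, each $E\in\cZ\setminus\cE$ is thus an endpoint of an open gap of some $H(x)$, and hence of a component of $\R\setminus\cZ$. There are only countably many such points.

\subsection{The inductive step}
In this subsection, primes mark objects associated with a new pair $(\alpha',v')$.

\begin{lemma}\label{step}
Let $(\alpha,v)$ be good, with $|\cZ\setminus\cE|=0$. Let $h\in[0,1]$, and let $F\subset\T$ be closed with $|F|<1/2$. There is a sequence of good pairs $(\alpha',v')$, where $\alpha'=p'/q'\downarrow\alpha$, $v'=v+h\chi$ and $0\le\chi\le1$, such that:
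\begin{enumerate}
\item $\supp\chi\cap F=\emptyset$, $|\supp\chi|\to0$, and $v'(n\alpha')\to v(n\alpha)$ for each $n$;
\item $\limsup|\cZ'|\le(1-h/8)|\cZ|$;
\item if $h=0$, the asymptotic velocity of $H'(0)$ satisfies $\|Q'\delta_0\|^2>1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $p'q-pq'=1$ with $q'\to\infty$, so that $\er=\alpha'-\alpha=1/(qq')$. All estimates below are uniform in $x$ and in $E$ from a fixed compact set $K\subset\cE$.

\emph{Changing the frequency.} We use one normal form step, as in \cite{AFK}. Since $\det B=2i$ and the columns of $B$ are complex conjugate, \eqref{conj} gives
$$
B(x+\alpha')^{-1}S(x)B(x)=\left(I+\er\begin{pmatrix}i\kappa&b\\ \bar b&-i\kappa\end{pmatrix}(x)\right)\Omega_{\omega(x)}+O(\er^2),
$$
where $\kappa$ and $b$ are smooth and $\kappa$ is real. The sum $\Theta(x)=\sum_{j<q}\omega(x+j\alpha)$ satisfies $2\cos\Theta=D$, so $e^{2i\Theta}\ne1$. Hence the equation
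$$
\beta(x+\alpha)-e^{2i\omega(x)}\beta(x)=b(x)
$$
has a smooth solution. With $\widetilde B=B\left(\begin{smallmatrix}1&\er\beta\\ \er\bar\beta&1\end{smallmatrix}\right)$, we get
$$
\widetilde B(x+\alpha')^{-1}S(x)\widetilde B(x)=\Omega_{\omega(x)+\er\kappa(x)}+O(\er^2).
$$
Multiply at most $q'$ of these identities. We find that the transfer matrices $\widetilde M_n$ of $(\alpha',v)$ are uniformly bounded for $n\le q'$. Replacing the Riemann sums of smooth periodic functions by integrals, we also find
\begin{equation}\label{adiabatic}
\widetilde M_{q'}(x)=B(x)\Omega_\theta B(x)^{-1}+O(\er),\qquad\theta=q'\!\int\omega\,dx+\frac1q\int\kappa\,dx.
\end{equation}
We have $\partial_ED\ne0$ when $|D|<2$. So $\partial_E\Theta$ is nonzero, with a sign independent of $x$, and $\frac d{dE}\int\omega\,dx\ne0$ on $\cE$. By the Riemann--Lebesgue lemma, $(E,\theta(E)\bmod2\pi)$ becomes equidistributed in $K\times(\R/2\pi\Z)$ as $q'\to\infty$.

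\emph{Adding the bump.} Choose $x_1$ so that neither $x_1$ nor $x_1+\alpha$ lies in $F\cup q^{-1}\Z$. Replacing $x_1$ by $x_1+\alpha$ if necessary, we may assume that $r(E,x_1)\ge1/2$ on at least half of $\cE$, in measure. Let $\chi$ be smooth, equal to $1$ at a point of $(q')^{-1}\Z$ nearest to $x_1$, and supported within $(q')^{-2}$ of that point. Then (1) holds for large $q'$.

Each orbit $x+(q')^{-1}\Z$ meets $\supp\chi$ at most once. Let $c(x)\in[0,1]$ be the sum of $\chi$ over this orbit. Then $c(0)=1$, and $c=0$ outside a set of measure $2/q'$. The matrices $M'_n$, $n\le q'$, are uniformly bounded. Raising the potential at one site by $a$ multiplies $S$ on the right by $\left(\begin{smallmatrix}1&0\\a&1\end{smallmatrix}\right)$. So \eqref{adiabatic} and cyclicity of the trace give
\begin{equation}\label{disc}
D'(E,x)=2\cos\theta-2hc(x)\,r(E,x_1)\sin\theta+o(1).
\end{equation}

\emph{Proof of \textup{(2)}.} For $a\ge0$, the inequality $|\cos\theta-a\sin\theta|>1$ holds on a proportion $\frac2\pi\arctan a$ of the circle. This proportion is at least $h/4$ when $a\ge h/2$. By \eqref{disc} at $x=0$ and equidistribution,
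$$
\liminf|K\setminus\cZ'|\ge\tfrac h4\,|\{E\in K:r(E,x_1)\ge1/2\}|.
$$
Also $|\cZ'\setminus\cZ|\to0$ by \eqref{usc}. Letting $K$ exhaust $\cE$ proves (2).

\emph{Goodness and \textup{(3)}.} Now take $K\subset\{\bar\tau<1\}$ to be the closure of an open set of $\mu_0$-measure greater than $1/2$. By (1), $\mu_0'\to\mu_0$ weakly, so $\liminf\mu_0'(K)>1/2$.

A Floquet solution $u$ of $H'(0)$, normalized as above, has $|u_n|^2=2r'(E,n\alpha')$. The bound on the transfer matrices gives $|u_0|^2\le C(|u_n|^2+|u_{n-1}|^2)$ for $1\le n\le q'$. Averaging over $n$, we get $r'(E,0)\le C\tau_0'(E)$ on $K$. The uniform distribution of $\arccos(D'/2)$ then yields
$$
\mu_0'\bigl(\{E\in K:|D'(E,0)|>2-\delta\}\bigr)\le C\sqrt\delta.
$$
Fix $\delta>0$ so that $K'=\{E\in K:|D'(E,0)|\le2-\delta\}$ satisfies $\mu'_0(K')>1/2$ for all large $q'$.

On $K'$, formula \eqref{disc} at $x=0$ shows that $|\sin\theta|$ is bounded away from zero. The main term of \eqref{disc} is affine in $c$, and its modulus stays away from $2$ at both $c=0$ and $c=1$. Hence $|D'(E,x)|\le2-\delta_1$ on $K'\times\T$, for some $\delta_1>0$ independent of $q'$. In particular, $K'\subset\cE'$.

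By \eqref{rformula}, $r'$ is uniformly bounded on $K'\times\T$. By \eqref{rformula} and \eqref{adiabatic}, $r'=r+o(1)$ wherever $hc(x)=0$. Thus $\bar\tau'=\bar\tau+o(1)<1$ on $K'$, and the new pair is good.

If $h=0$, the same estimate gives $\tau_0'=\bar\tau+o(1)<1$ on $K'$. By Theorem \ref{main}, $\|Q'\delta_0\|^2=\int(\tau'_0)^{-2}d\mu_0'>1/2$.
\end{proof}

\subsection{Passing to the limit}
Start from $(0,0)$. Stage $k\ge1$ consists of two applications of Lemma \ref{step}. Before each of them, make a small uniform correction of $v$ so that $|\cZ\setminus\cE|=0$.

First apply the lemma with $h=0$. At phase $0$ we obtain a periodic operator $H_k$ whose asymptotic velocity satisfies $\|Q_k\delta_0\|^2>1/2$. Choose $T_k>k$ so that, for this operator,
\begin{equation}\label{window}
\|(A_{T_k}-Q_k)\delta_n\|<1/k\qquad(|n|\le k).
\end{equation}
Then apply the lemma with $h=1/k$, taking for $F$ the union of the supports of the earlier bumps. Denote the new bump by $\chi_k$ and the resulting set $\cZ$ by $\cZ_k$.

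Each operation can be made to change $(\alpha,v)$ arbitrarily little in $\R\times L^1$. The same is true of its effect on the potential at phase $0$ in any prescribed finite window. We may therefore arrange all of the following.
\begin{enumerate}
\item The frequencies converge to an irrational $\alpha$, the supports of the $\chi_k$ have total measure less than $1/2$, and the uniform norms of the corrections have sum less than $1$. Since these supports are disjoint, $\sum_k\chi_k/k$ converges uniformly, and the limiting function $v$ is continuous.
\item $|\cZ_k|\le(1-\frac1{8k})|\cZ_{k-1}|+2^{-k}$ and $|\cZ(\alpha,v)|\le|\cZ_k|+1/k$. Here we use \eqref{usc}. It follows that $|\cZ(\alpha,v)|=0$.
\item The limiting operator $H(0)$ satisfies \eqref{window}, with $2/k$ in place of $1/k$. This is possible because $A_T\delta_n$ is continuous under bounded pointwise convergence of potentials.
\end{enumerate}
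By (2) and Theorem \ref{main}, no $H(x)$ has absolutely continuous spectrum, and $Q(x)=0$ almost surely.

Suppose that $A_T\to Q_*$ strongly at $x=0$. Then $Q_*$ is self-adjoint, and it commutes with $H(0)$ because $\|[H,A_T]\|\le4/T$. By (3), $Q_*\delta_n=\lim_kQ_k\delta_n$ for all $n$, so $Q_*\ne0$.

For a periodic operator, the limits of $A_T$ as $T\to\pm\infty$ coincide: in each Floquet fiber, both are the diagonal part of $A$ with respect to the eigenspaces of $H$. Complex conjugation takes $A_T$ to $-A_{-T}$. Hence every $Q_k$ has purely imaginary matrix elements, and so does $Q_*$.

On the other hand, the singular spectrum of a Schr\"odinger operator on $\Z$ is simple, by the Kac--Gilbert theorem \cite{S2}. So $Q_*$ is a real function of $H(0)$ and has real matrix elements. This forces $Q_*=0$, a contradiction.

Finally, Theorem \ref{main}(1) now shows that $\cH_{\exc}\ne\{0\}$ at $x=0$. Thus $\max g>0$, and $\mathfrak v_*>0$ by Theorem \ref{LRth}.\qed

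\section{Proofs of Corollaries \ref{analytic} and \ref{sharp}}
\begin{proof}[Proof of Corollary \ref{analytic}]
Suppose that $\tau=\tau(E)<\infty$. We first construct an $L^2$ conjugacy to rotations at the energy $E$, by a Kotani-type argument; compare \cite{DS,AKr}.

For $z=E+iy$, $y>0$, the Weyl function $\xi(x)=-1/G_{(-\infty,-1]}(-1,-1;z)$ takes values in the upper half-plane $\C_+$. It satisfies
$$
\xi(x+\alpha)=z-v(x)-1/\xi(x),\qquad\gamma(z)=\int\log|\xi|\,dx.
$$
Put $\rho=|\xi|^2/\im\xi$. Taking imaginary parts gives $\im\xi(x+\alpha)=y+1/\rho(x)$. Therefore
$$
\frac1{\im\xi(x+\alpha)}\le\rho(x),\qquad\int\log(1+y\rho)\,dx=2\gamma(z)\le2\tau y.
$$
In particular, $\int\min(\rho,R)\,dx\le2\tau(1+yR)$ for every $R$. So the images of Lebesgue measure under $x\mapsto(x,\xi(x))$ are tight on $\T\times\C_+$ along a sequence $y\to0$. A weak limit $\sigma$ is invariant under the M\"obius action of the cocycle at $E$, and both $|\xi|^2/\im\xi$ and $1/\im\xi$ have $\sigma$-integral at most $2\tau$.

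The matrices
$$
P_\xi=\frac1{\im\xi}\begin{pmatrix}|\xi|^2&\re\xi\\ \re\xi&1\end{pmatrix}
$$
parametrize the real positive definite matrices of determinant one, and $P_{S\cdot\xi}=SP_\xi S^T$. Let $P(x)$ be the average of $P_\xi$ over the conditional measure of $\sigma$ at $x$. Then $P(x+\alpha)=S(x)P(x)S(x)^T$, and $\det P\ge1$ by Minkowski's determinant inequality. Writing $P/\sqrt{\det P}=P_{\xi_0}$ defines an invariant section $\xi_0$. Normalize the vector $(\xi_0,1)^T$ as in Section 7. This gives $B\in L^2$ satisfying \eqref{conj} almost everywhere, with $0<\int r\,dx\le\tau$.

Now fix real $y_0,\er_0$. Conjugate by $B$ the cocycle at energy $E+i\delta y_0$ and phase $x+i\delta\er_0$. The result is
$$
\Omega_{\omega(x)}\left(I+\bigl(\delta f(x)+O(\delta^2r(x))\bigr)\begin{pmatrix}1&1\\-1&-1\end{pmatrix}\right),\qquad f=(y_0-\er_0\partial_xv)\,r.
$$
The Hermitian part of the last matrix is $\sigma^z$, which commutes with every $\Omega_\theta$. Let $\Pi_n(x)$ be the product of $n$ consecutive factors of this cocycle. As $\delta\downarrow0$, it follows that
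$$
\delta^{-1}\log\|\Pi_n(x)\|\to\Bigl|\sum_{j<n}f(x+j\alpha)\Bigr|,
$$
and the left side is dominated by $C\sum_{j<n}r(x+j\alpha)$. The Lyapunov exponent is at most $n^{-1}\int\log\|\Pi_n\|\,dx$. Let $\delta\to0$ and then $n\to\infty$. The $L^1$ ergodic theorem gives
\begin{equation}\label{slope}
\limsup_{\delta\downarrow0}\frac{\gamma(E+i\delta y_0,\delta\er_0)}\delta\le\left|y_0\int r\,dx-\er_0\int r\,\partial_xv\,dx\right|.
\end{equation}

Take $y_0=1$, $z=E+i\delta$, and $\er_0$ small, of either sign. Then $\im(z-v)\ge\delta/2$ on the strip $|\im x|\le\delta|\er_0|$. So $\xi$ extends holomorphically to this strip, with values in $\C_+$. The direction $(\xi,1)^T$ is invariant, with multiplier $\xi$. By Cauchy's theorem for $\log\xi$,
$$
\gamma(z,\delta\er_0)\ge\int\log|\xi(x+i\delta\er_0)|\,dx=\gamma(z).
$$
Thus the left side of \eqref{slope} is at least $\tau\ge\int r\,dx>0$. As the sign of $\er_0$ is arbitrary, this forces $\int r\,\partial_xv\,dx=0$.

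Taking $y_0=0$ in \eqref{slope} now gives $\gamma(E,\er)=o(\er)$. By Avila's quantization theorem \cite{A2}, $\gamma(E,\cdot)$ is convex and piecewise linear, with slopes in $2\pi\Z$. Hence it vanishes near $0$, and $E$ is subcritical.

The almost Mathieu operator with $|\lambda|<1$ has purely absolutely continuous spectrum for every irrational $\alpha$ and every $x$ \cite{A1}, so Theorem \ref{main}(1) applies on all of $\ell^2(\Z)$. For $|\lambda|\ge1$, Herman's subharmonicity bound $\gamma(E,\er)\ge\log|\lambda|+2\pi|\er|$ excludes subcritical energies. Hence $g\equiv0$, and the claims follow from Theorems \ref{main}(1) and \ref{LRth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
We must show that $\esssup g\ge g(E_0)$ whenever $\tau_0=\tau(E_0)<\infty$. By \eqref{poisson} and dominated convergence,
$$
\delta^{-1}\gamma(E_0+\delta\zeta)\to\tau_0|\im\zeta|\qquad(\delta\downarrow0,\ \im\zeta\ne0).
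$$
These functions are locally uniformly bounded in $\C$, because they increase with $|\im\zeta|$. Taking distributional Laplacians, we see that the measures $\delta^{-1}N(E_0+\delta\,\cdot)$ converge vaguely to $\tau_0/\pi$ times Lebesgue measure.

Let $I=[E_0-\delta,E_0+\delta]$. It follows that $\pi N(I)=(2\tau_0+o(1))\delta$, and that the longest intersection of $I$ with a gap has length $o(\delta)$. The labels of any two gaps meeting $I$ satisfy $\operatorname{dist}((k-k')\cdot\alpha,\Z)\le C\delta$. By the Diophantine condition, all but at most one of these labels have $|k|\ge c\delta^{-a}$, for some $a>0$. The corresponding gaps have total length $o(\delta)$. Hence $|I\cap\cZ|=(2+o(1))\delta$.

By Lemma \ref{glemma}, $\int_{I\cap\cZ}\tau\,dE\le\pi N(I)$. Letting $\delta\to0$ gives $\operatorname{ess\,inf}\tau\le\tau_0$. Thus $\esssup g=\max g$, and Theorems \ref{main} and \ref{LRth} complete the proof.
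\end{proof}

\end{document}
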